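\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{CP}}
\newcommand{\calj}{\mathcal{J}}
\newcommand{\cald}{\mathcal{D}}
\DeclareMathOperator{\symp}{Symp}
\DeclareMathOperator{\ham}{Ham}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Hamiltonian loops of blown-up K3 surfaces]
{Hamiltonian loops of blown-up K3 surfaces and pseudoholomorphic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hamiltonian group of a closed simply-connected symplectic
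4-manifold can have an infinitely generated fundamental group. In our examples,
which include a K3 surface blown up at two points, every homotopy group of the
Hamiltonian group has infinite rank, and so does its kernel to the diffeomorphism
group. The proof adapts Smirnov's difference of Kronheimer invariants, with
pseudoholomorphic tori in place of monopoles.
\end{abstract}

\maketitle

\section{Main result}
For a closed simply-connected symplectic 4-manifold $(X,\omega)$, the Hamiltonian
group $\ham(X,\omega)$ is the identity component of $\symp(X,\omega)$. For
$n\geq1$ put
\[
K_n(X,\omega)=\ker\left[\pi_n\ham(X,\omega)\to\pi_n\diff(X)\right].
\]
The group $\pi_1\ham(X,\omega)$ has been computed for $\pp^2$ and rational ruled
surfaces \cite{Gr,AM} and for blow-ups of the plane at a few points (see
\cite{LLW}). It is finitely generated in all these cases. K\k{e}dra \cite{Ke} and
McDuff \cite{McD-blowup} obtained Hamiltonian loops on blow-ups by moving the
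centre over a 2-sphere; on a simply-connected manifold this gives a finitely
generated group of loops. One degree lower, finite generation is known to fail:
Sheridan and Smith \cite{ShS} found K3 surfaces whose smoothly trivial symplectic
mapping class group is infinitely generated, and many more examples were given by
Smirnov \cite{Sm-K3,Sm-tori} and Mu\~noz-Ech\'aniz \cite{ME}. Baraglia \cite{Ba}
and Lin \cite{Lin} showed that $\pi_1\diff(X)$ can have infinite rank, but their
constructions do not give Hamiltonian loops. To our knowledge it has remained open
whether $\pi_1\ham$ is finitely generated for every closed simply-connected
symplectic manifold. We show that it is not.

\begin{theorem}\label{t:main}
There is a projective surface $X$, the blow-up of a K3 surface at two points, with
an integral K\"ahler form $\omega$ such that $K_n(X,\omega)$ has infinite rank for
every $n\geq1$. In particular, $\pi_1\ham(X,\omega)$ is infinitely generated.

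Moreover, under the Samelson product, $\bigoplus_nK_n(X,\omega)\otimes\qq$
contains a free graded Lie algebra on infinitely many generators of degree one.
\end{theorem}

The phenomenon is not special to K3 surfaces.

\begin{theorem}\label{t:general}
Let $(Y,\omega_0)$ be a closed simply-connected symplectic 4-manifold containing a
Lagrangian torus with primitive homology class. After an arbitrarily small
perturbation of $\omega_0$ and two arbitrarily small blow-ups, one obtains a
symplectic manifold $(X,\omega)$ whose groups $K_n(X,\omega)$ satisfy all the
conclusions of Theorem~\ref{t:main}.
\end{theorem}

Our starting point is the invariant $Q_\delta-Q_{-\delta}$ of \cite{Sm-K3}. Each
term is Kronheimer's count \cite{Kr} of monopoles over a disc, in a class of
expected dimension $-2$ which has no solutions over the boundary because its area
is not positive. Neither term is an invariant of a symplectomorphism, but their
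difference is. We apply this idea to the classes $T-E_1$ and $T-E_2$, where $T$ is
a torus of square zero and area $1$, and $E_1,E_2$ are exceptional spheres of areas
$1$ and $2$. The two counts are then counts of tori through the two centres of the
blow-up. The argument has three steps.
\begin{enumerate}
\item The difference of the counts is a $\zz$-valued homomorphism $q$. It equals
$\pm1$ on a smoothly trivial symplectomorphism $f$, a relative of the elliptic
twists of \cite{SS,Sm-tori}.
\item Let $\cald$ be the codimension-two set of almost-complex structures for which
$E_2-E_1$ is represented by a sphere. The same difference splits $\cald$ into
disjoint closed pieces $\cald_k$, $k\in\zz$, which are shifted by $f$.
\item Each $\cald_k$ gives a class in $H^2(B\ham(X,\omega);\zz)$. These classes
separate the conjugates $f^k\gamma f^{-k}$ of one Hamiltonian loop $\gamma$. As
their supports are disjoint, they also detect Samelson products.
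\end{enumerate}
The use of such strata to define characteristic classes comes from
\cite{AM,McD-blowup}, and $\gamma$ is one of the loops of \cite{Ke,McD-blowup}.
The new point is that the stratum is disconnected, and that its pieces give
independent classes.

\begin{remark}
The loops $f^k\gamma f^{-k}$ are smoothly homotopic and have the same Hofer norm.
Since $f$ acts trivially on homology, they also have the same image under Seidel's
representation \cite{Sei}. Our method needs the two exceptional spheres, and it
says nothing about minimal manifolds.
\end{remark}

\section{Curves of small area}\label{s:curves}
We use \cite{MS} for transversality, orientations, Gromov compactness, positivity
of intersections and the adjunction inequality. Let $(X,\omega)$ be a closed
symplectic 4-manifold such that $\omega$ has integer periods, and let $\calj$ be
the contractible space of $\omega$-tame almost-complex structures. Every
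non-constant closed $J$-holomorphic curve has area at least $1$. Hence a curve of
area $1$ is simple, and a Gromov limit of such curves has exactly one non-constant
component.

Fix $T\in H_2(X;\zz)$ with
\begin{equation}\label{e:T}
\omega(T)=1,\qquad T\cdot T=0,\qquad c_1(T)=0.
\end{equation}
A \emph{$T$-curve} is a $J$-holomorphic map in the class $T$ from a closed
connected Riemann surface. By adjunction it is a sphere or an embedded torus. Set
\[
W=\{(J,x)\in\calj\times X\mid x\text{ lies on a $T$-curve of $J$}\},\qquad
U=(\calj\times X)-W.
\]

\begin{lemma}\label{l:count}
The set $W$ is closed and $U$ is connected. Counting tori with signs defines a
homomorphism
\[
H_2(\calj\times X,U;\zz)\to\zz,\qquad \Phi\mapsto\Phi\cdot W,
\]
which is invariant under symplectomorphisms preserving $T$.
\end{lemma}
\begin{proof}
Closedness is Gromov compactness. For $g=0,1$, the universal moduli space of
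$T$-curves of genus $g$ with one marked point maps to $\calj\times X$ by an
oriented Fredholm map of index $2g-4$. Let $\Phi$ be a map to $\calj\times X$ from
a compact manifold of dimension at most $3$. As all $T$-curves are simple, we can
perturb $\Phi$ to be transverse to both maps. It then misses the spheres. A
sequence of tori subconverges either smoothly or to a stable map whose
non-constant component is a sphere. So the fibre product of $\Phi$ with the space
of tori is compact. It is empty for a path, a finite signed set for a surface, and
an oriented cobordism for a 3-manifold. The assertions follow.
\end{proof}

For the rest of this section and the next we assume:
\begin{itemize}
\item[(A1)] $X$ is simply-connected and $b^+(X)>1$.
\item[(A2)] $E_1,E_2$ are classes of symplectic $(-1)$-spheres, with
$\omega(E_1)=1$, $\omega(E_2)=2$ and $E_1\cdot E_2=T\cdot E_1=T\cdot E_2=0$.
\item[(A3)] $\Phi\cdot W=0$ for every $\Phi\in H_2(\calj\times X;\zz)$.
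\end{itemize}

\begin{lemma}\label{l:exceptional}
For every $J\in\calj$, the genus zero stable $J$-curves in the class $E_i$ have one
and the same non-empty image $E_i(J)$. It is either an embedded sphere or, if
$i=2$, possibly two embedded spheres meeting transversally at one point. It is
disjoint from all $T$-curves of $J$.
\end{lemma}
\begin{proof}
A stable curve exists because the Gromov--Witten invariant of $E_i$ is $1$. If it
has one non-constant component, this is simple because $E_i$ is primitive, and
embedded by adjunction. Having negative square, it is then the only representative.

Otherwise $i=2$, and there are two distinct components $A,B$ of area $1$. They
meet, so $A\cdot B\geq1$. Adjunction gives $A^2+B^2\geq c_1(E_2)-4=-3$. Since
$(A+B)^2=-1$, equality holds throughout, so $A$ and $B$ are embedded and
$A\cdot B=1$. As $b^+(X)>1$, there are no symplectic spheres of non-negative square
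\cite{McD-ruled}. So we may assume $A^2=-1$ and $B^2=-2$. Now $E_2\cdot B=-1$, so
every representative of $E_2$ contains $B$. Its other component is homologous to
$A$, and thus equals $A$.

A $T$-curve has square zero, so it is not a component of $E_i(J)$. Since
$T\cdot E_i=0$, positivity of intersections shows that it misses $E_i(J)$.
\end{proof}

Put $C=E_2-E_1$. Then $\omega(C)=1$, $C^2=-2$, $c_1(C)=0$ and $C\cdot E_1=1$. Define
\[
\cald=\{J\in\calj\mid\text{there is a $J$-holomorphic sphere in the class }C\}.
\]
This set is closed because $\omega(C)=1$. For $J\in\cald$ the sphere $C(J)$ is
embedded and unique, and
\begin{equation}\label{e:broken}
E_2(J)=E_1(J)\cup C(J).
\end{equation}
The normal Cauchy--Riemann operator of $C(J)$ acts on a line bundle of degree $-2$,
so it has no kernel and a two-dimensional cokernel. It is standard that $\cald$ is
therefore a co-oriented submanifold of $\calj$ of codimension $2$, whose normal
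space at $J$ is this cokernel \cite{AM,AGK}.

\section{The homomorphism $q$}\label{s:q}
Since $\calj\times X$ is simply-connected, every loop in $U$ bounds a disc $\Phi$
in $\calj\times X$. By (A3), the number $\Phi\cdot W$ depends only on the loop.
This defines a class $\lk\in H^1(U;\zz)$. Represent it by a map
$\varphi\colon U\to\rr/\zz$. By Lemma~\ref{l:exceptional}, the sets
\[
M_i=\{(J,x)\mid x\in E_i(J)\},\qquad i=1,2,
\]
are contained in $U$.

\begin{lemma}\label{l:lift}
Each $M_i$ is connected, and $\varphi|_{M_i}$ lifts to a continuous function
$\varphi_i\colon M_i\to\rr$.
\end{lemma}
\begin{proof}
By Gromov compactness and Lemma~\ref{l:exceptional}, $M_i$ is closed in
$\calj\times X$. So $M_i\to\calj$ is a closed surjection of metrizable spaces. Its
fibres are connected and have no first cohomology. By the Vietoris--Begle theorem
\cite[\S6.9]{Sp}, it induces isomorphisms of \v{C}ech cohomology in degrees $0$ and
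$1$. As $\calj$ is contractible, $M_i$ is connected and
$[M_i,\rr/\zz]=\check H^1(M_i;\zz)=0$.
\end{proof}

Fix such lifts. Let $\alpha\colon[0,1]\to U$ be a path from $M_1$ to $M_2$. Let
$\tilde\varphi\colon[0,1]\to\rr$ be the lift of $\varphi\circ\alpha$ starting at
$\varphi_1(\alpha(0))$, and set
\[
\ell(\alpha)=\tilde\varphi(1)-\varphi_2(\alpha(1))\in\zz.
\]
Suppose that a square $\Phi$ in $\calj\times X$ has two such paths $\alpha,\alpha'$
as its vertical sides, its bottom in $M_1$ and its top in $M_2$. The variation of
$\varphi$ around its boundary is $\lk(\partial\Phi)$. Hence
\begin{equation}\label{e:square}
\ell(\alpha')-\ell(\alpha)=\pm\,\Phi\cdot W.
\end{equation}

\begin{lemma}\label{l:q}
Let $g$ be a symplectomorphism fixing the classes $T,E_1,E_2$. The integer
$q(g)=\ell(g\alpha)-\ell(\alpha)$ is independent of $\alpha$. In particular, $q$ is
a homomorphism.
\end{lemma}
\begin{proof}
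The action of $g$ on $\calj\times X$ preserves $U$, $M_1$, $M_2$ and the class
$\lk$. So $\varphi\circ g=\varphi+h$ modulo $\zz$ for a continuous
$h\colon U\to\rr$. Since $M_i$ is connected, $\varphi_i\circ g=\varphi_i+h+n_i$ on
$M_i$ for some integer $n_i$. Substituting in the definition gives
$\ell(g\alpha)-\ell(\alpha)=n_1-n_2$.
\end{proof}

Over $\cald$ we have $M_1\subset M_2$, by \eqref{e:broken}. Applied to constant
paths, $\ell$ is the continuous integer-valued function $\varphi_1-\varphi_2$ on
$M_1|_{\cald}$. It is constant on the connected fibres $E_1(J)$, so it descends to
a locally constant function on $\cald$. Let $\cald_k\subset\cald$ be the set where
this function equals $k$. We have proved:

\begin{proposition}\label{p:pieces}
The sets $\cald_k$, $k\in\zz$, are disjoint closed co-oriented submanifolds of
$\calj$ of codimension $2$, with union $\cald$. Each is invariant under the
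connected group $\ham(X,\omega)$. For $g$ as in Lemma~\ref{l:q}, we have
$g(\cald_k)=\cald_{k+q(g)}$.
\end{proposition}

\section{Blow-ups of flat tubes}\label{s:tubes}
Let $T^2=\cc/\zz[i]$. Give $T^2\times\cc$ the coordinates $(z,w)$ and the form
$\frac i2(dz\wedge d\bar z+dw\wedge d\bar w)$. For $|\zeta|<1$, let $J^\zeta$ be
the linear complex structure with holomorphic coordinates
\[
u=\frac{z+\zeta\bar w}{\sqrt{1-|\zeta|^2}},\qquad
v=\frac{w+\zeta\bar z}{\sqrt{1-|\zeta|^2}},\qquad\text{and put}\quad
a(\zeta)=\sqrt{\frac{1+|\zeta|^2}{1-|\zeta|^2}}.
\]
Direct computation gives the following facts.
\begin{itemize}
\item[(F1)] The symplectic form equals $\frac i2(du\wedge d\bar u+dv\wedge d\bar v)$.
So $J^\zeta$ is compatible with it and defines a flat metric.
\item[(F2)] In this metric the shortest closed geodesic has length
$a(\zeta)\geq1$, and $w$ is $a(\zeta)$-Lipschitz.
\item[(F3)] The rotation $w\mapsto e^{i\theta}w$ takes $J^\zeta$ to
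$J^{e^{i\theta}\zeta}$.
\item[(F4)] The integral of $du\wedge dv$ over $T^2\times\{0\}$ is non-zero if
$\zeta\neq0$.
\end{itemize}
By (F2), $T^2\times\cc$ contains arbitrarily large balls, an observation due to
Polterovich. We also use the monotonicity inequality: a closed holomorphic curve
through the centre of an embedded flat ball of radius $r$ has area at least
$\pi r^2$ in that ball.

Next we fix local models for the blow-ups. Let $B(r)\subset\cc^2$ be the ball of
radius $r$, and let $V$ be the blow-up of $\cc^2$ at the origin. Choose
$\rho_0\geq2$ so that $V$ carries K\"ahler forms which are standard outside
$B(\rho_0)$ and give the exceptional curve area $1$ and area $2$, respectively. In
the chart $(z_1,b)$ of $V$, where $z_2=z_1b$, let $V_t$ be the blow-up of $V$ at
the point $(t,0)$. Write $E_2$ for the class of the first exceptional curve and
$E_1$ for that of the second. In $V_0$ the second centre lies on the first
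exceptional curve, whose strict transform has class $C=E_2-E_1$.

\begin{lemma}\label{l:local}
There are $\rho\geq10\rho_0$ and a smooth family of K\"ahler forms $\sigma_t$ on
$V_t$, $0\leq t\leq3\rho_0$, standard outside $B(\rho)$, with $\sigma_t(E_1)=1$ and
$\sigma_t(E_2)=2$. The form $\sigma_0$ is invariant under the diagonal torus of
$U(2)$.
\end{lemma}
\begin{proof}
The identity of $\cc^2$ and the maps $[z_1:z_2]$ and $[z_1(z_1-t):z_2]$ embed $V_t$
in $\cc^2\times\pp^1\times\pp^1$. The product form, with lines of area $1$,
restricts to a K\"ahler form with the required areas. Away from the exceptional
curves it is $\omega_{\rm std}+\frac i{2\pi}\partial\bar\partial G_t$, where
\[
G_t=\log(|z_1|^2+|z_2|^2)+\log(|z_1(z_1-t)|^2+|z_2|^2).
\]
Replace $G_t$ by $\chi(|z|/\rho)G_t$, where $\chi\geq0$ equals $1$ on
$[0,\frac12]$ and $0$ near $[1,\infty)$. On $\rho/2\leq|z|\leq\rho$ the function
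$G_t$ is plurisubharmonic, $G_t=O(\log\rho)$ and $dG_t=O(1)$. The terms involving
derivatives of $\chi$ thus tend to zero as $\rho\to\infty$, and the new form is
K\"ahler for large $\rho$.
\end{proof}

\begin{definition}
Let $(Y,\omega_Y)$ be a closed simply-connected symplectic 4-manifold with integer
periods and $b^+(Y)>1$. We call it \emph{admissible} if:
\begin{enumerate}
\item for some $\zeta_0\in(0,1)$ with $a=a(\zeta_0)>4\rho$, it contains a
symplectically embedded copy of $P=T^2\times\{|w|\leq8\rho a\}$;
\item for $T=[T^2\times\{0\}]$, some $\omega_Y$-tame almost-complex structure has
no $T$-curves.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:kummer}
There is an admissible K\"ahler K3 surface whose complex structure equals
$J^{\zeta_0}$ on $P$.
\end{lemma}
\begin{proof}
For a large integer $m$, let $A=\cc/\sqrt{m+1}\,\zz[i]\times\cc/\sqrt m\,\zz[i]$,
with coordinates $(u,v)$. Its standard flat form has integer periods. In the
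coordinates
\[
z=\sqrt{m+1}\,u-\sqrt m\,\bar v,\qquad w=\sqrt{m+1}\,v-\sqrt m\,\bar u,
\]
its complex structure is $J^{\zeta_0}$ with $\zeta_0^2=m/(m+1)$, so $a^2=2m+1$.
The function $w$ defines a fibration $A\to\cc/L\zz[i]$, $L=\sqrt{m(m+1)}$, with
fibre $T^2$. The sixteen points of order at most two lie over $\frac L2\zz[i]$.

Let $Y$ be the Kummer surface of $A$, with exceptional curves $C_1,\dots,C_{16}$.
The image of $H_2(A;\zz)$ in $H_2(Y;\zz)$ is primitive
\cite[Ch.~VIII]{BHPV}. So some $\kappa\in H^2(Y;\zz)$ agrees on this image with the
flat form. Adding multiples of the $C_j$, we arrange that
$\kappa\cdot C_j\in\{1,2\}$. For large $m$ the class $\kappa$ has a K\"ahler
representative $\omega_Y$ which is the flat form outside sixteen balls of radius
independent of $m$. It is obtained by gluing in local models with the prescribed
areas, cut off as in Lemma~\ref{l:local}.

We have $a\to\infty$ and $L/a\to\infty$ as $m\to\infty$. So by (F2), for large $m$
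the preimage in $A$ of the disc $|w-L/4|\leq8\rho a$ misses these balls and its
own image under $-1$. It gives $P\subset Y$. The form $du\wedge dv$ descends to a
holomorphic form on $Y$, so by (F4) there are no $T$-curves.
\end{proof}

\begin{lemma}\label{l:lagrangian}
In the setting of Theorem~\ref{t:general}, there are arbitrarily small
perturbations of $\omega_0$ having arbitrarily large admissible multiples.
\end{lemma}
\begin{proof}
Let $T$ be the class of the Lagrangian torus. Since $T\neq0$ and
$T^2=\omega_0(T)=0$, we have $b^+(Y)>1$. Classes vanishing on $T$ are represented by
forms vanishing near the torus. So after a small perturbation away from the torus
and a rescaling, $\omega_0$ has integer periods. Take Weinstein coordinates
$q\in\rr^2/\zz^2$, $|p|\leq r$, in which $\omega_0=dp_1\wedge dq_1+dp_2\wedge dq_2$.
As $T$ is primitive, there is a closed form $\eta$ with integer periods which
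equals $dq_1\wedge dq_2$ in this neighbourhood. For large integers $N$, the form
$\omega_Y=N\omega_0+\eta$ is symplectic. The coordinates
\[
z=(q_1+Np_2)+i(q_2-Np_1),\qquad w=N(p_2+ip_1)
\]
identify the neighbourhood symplectically with $T^2\times\{|w|\leq Nr\}$, which
gives (1). For large $N$, the form $\omega_Y$ tames a fixed $\omega_0$-compatible
structure. That structure has no $T$-curves, since $\omega_0(T)=0$.
\end{proof}

From now on $Y$ is admissible. Choose an $\omega_Y$-tame structure $J$ equal to
$J^{\zeta_0}$ on $P$; for Lemma~\ref{l:kummer}, take the integrable one. Let
$x_1=(0,0)$ and $x_2=(0,5\rho a)$. By (F2), the flat balls of radius $2\rho$ about
these points are embedded in $P$. They lie in $\{|w|\leq2\rho a\}$ and
$\{|w|\geq3\rho a\}$, respectively. Let $(X,\omega)$ be the blow-up of $Y$ at $x_1$
and $x_2$, using the local models of areas $1$ and $2$ in the balls of radius
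$\rho_0$. In the case of Lemma~\ref{l:kummer}, $\omega$ is an integral K\"ahler
form, so $X$ is projective.

\begin{lemma}\label{l:compare}
Let $J'$ be an $\omega_Y$-tame structure equal to $J^{\zeta_0}$ on the balls of
radius $\rho_0+1$ about $x_1$ and $x_2$, and lift it to $X$. The blow-down map
identifies its $T$-curves in $X$ with those in $Y$, so for families of such
structures the intersection numbers with $W$ in $X$ and in $Y$ agree. Moreover, $X$
satisfies \eqref{e:T} and {\rm(A1)--(A3)}.
\end{lemma}
\begin{proof}
In $X$, the $T$-curves miss the exceptional curves. In $Y$, they miss the balls of
radius $\rho_0$, by monotonicity. This gives the identification. No $T$-curve is
contained in a ball, so transversality can be achieved by perturbing outside the
balls, and the counts agree.

Only (A3) remains to be checked. The classes $E_i$ are represented in $M_i\subset U$.
A class in $H_2(Y;\zz)$ is represented by a surface $S$ missing $x_1$ and $x_2$, and
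$(\{J\}\times S)\cdot W$ can be computed in $Y$. There it does not depend on $J$,
and it vanishes by condition (2).
\end{proof}

\section{The twist $f$}
Let $\beta\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,2\rho a]$ and to
$0$ on $[3\rho a,\infty)$. The maps
\[
h_\theta(z,w)=(z,e^{i\theta\beta(|w|)}w)
\]
extend by the identity to symplectomorphisms of $Y$. The map $h_{2\pi}$ is the
identity on the balls of radius $2\rho$ about $x_1$ and $x_2$. So it induces a
symplectomorphism $f$ of $X$.

\begin{proposition}\label{p:twist}
The map $f$ is smoothly isotopic to the identity, and $q(f)=\pm1$.
\end{proposition}
\begin{proof}
The blow-ups at $x_1$ with respect to $J^{\zeta_0}$ and $J^0$ are diffeomorphic by
a map which is the identity outside a small ball. Near $x_1$ the map $h_\theta$ is
$J^0$-holomorphic, so it lifts to the second blow-up for all $\theta$. This gives
the smooth isotopy.

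To compute $q(f)$, let $D=\{|\zeta|\leq\zeta_0\}$. For $\zeta\in D$, define a tame
structure $I_\zeta$ on $Y$ by
\[
I_\zeta=J^{\beta(|w|)\zeta+(1-\beta(|w|))\zeta_0}\ \text{ on }P,\qquad
I_\zeta=J\ \text{ elsewhere.}
\]
Thus $I_{\zeta_0}=J$. Let $c\colon[0,1]\to P$ be the straight segment from $x_1$
to $x_2$ in $\{z=0\}$. Each of its points is the centre of an embedded flat unit
ball, so no $T$-curve of $J$ meets $c$. Consider the square
\[
\Phi(\theta,s)=h_\theta^{-1}\big(I_{\zeta_0e^{i\theta}},\,c(s)\big),\qquad
0\leq\theta\leq2\pi,\quad 0\leq s\leq1.
\]
By (F3), all its almost-complex structures equal $J^{\zeta_0}$ on the balls of
radius $2\rho$. Its arcs are straight near $x_1$ and $x_2$. So $\Phi$ lifts to $X$,
with bottom in $M_1$ and top in $M_2$. If $\alpha$ is the side $\theta=0$, then the
side $\theta=2\pi$ is $f^{-1}\alpha$. By \eqref{e:square} and
Lemma~\ref{l:compare}, $q(f)=\pm\Phi\cdot W$, computed in $Y$.

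Applying $h_{t\theta}$, $0\leq t\leq1$, deforms $\Phi$ to the cylinder
$(\zeta,s)\mapsto(I_\zeta,c(s))$, $\zeta\in\partial D$. The boundary stays off $W$,
because $W$ is invariant under these symplectomorphisms. The cylinder extends over
$D\times[0,1]$. Therefore
\[
q(f)=\pm(Q_1-Q_2),
\]
where $Q_i$ is the signed number of $T$-curves through $x_i$ in the family
$\{I_\zeta\}_{\zeta\in D}$.

On the unit ball about $x_2$ every $I_\zeta$ equals $J^{\zeta_0}$, so $Q_2=0$ by
monotonicity.

Now take a $T$-curve of $I_\zeta$ through $x_1$. On $\{|w|\leq2\rho a\}$ we have
$I_\zeta=J^\zeta$. By (F2), this region contains the ball of radius $3/2$ about
$x_1$ for the metric of $J^\zeta$, and open balls of radius $1/2$ are embedded. If
the curve had a point at distance $1$ from $x_1$, it would pass through the centres
of two disjoint such balls and have area at least $\pi/2>1$. So it stays in the
region where $I_\zeta=J^\zeta$. By (F4) we get $\zeta=0$, and then the curve is
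$\{w=0\}$.

It remains to check transversality at this solution. A graph $w=g(z)$ is
$J^\zeta$-holomorphic when $du\wedge dv$ vanishes on it. The linearization of this
equation and of the point constraint at $(g,\zeta)=(0,0)$ is
\[
C^\infty(T^2,\cc)\oplus\cc\to C^\infty(T^2,\cc)\oplus\cc,\qquad
(g,\zeta)\mapsto(\partial_{\bar z}g+\zeta,\ g(0)).
\]
This is an isomorphism, since both the kernel and the cokernel of
$\partial_{\bar z}$ are given by the constants. Hence $Q_1=\pm1$.
\end{proof}

\section{A Hamiltonian loop}
Write $G=\ham(X,\omega)$. For a $G$-space $Z$, let $Z_G=Z\times_GEG$. Since $\calj$
is contractible, $\calj_G\simeq BG$, and so $\pi_2(\calj_G)=\pi_1(G)$. By
Proposition~\ref{p:pieces} and the connectedness of $G$, each $\cald_k$ has an
equivariant Thom class
\[
u_k\in H^2\big(\calj_G,(\calj-\cald_k)_G;\zz\big).
\]
Its restriction to $(\cald_k)_G$ is the Euler class of the normal bundle.

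\begin{proposition}\label{p:loop}
For some $k$ there is a map $s\colon S^2\to(\cald_k)_G$ with
$\langle u_k,s\rangle=\pm1$.
\end{proposition}
\begin{proof}
We first bring the two centres together. Slide $x_1$, with its ball of radius
$\rho_0$, along a shortest flat geodesic towards $x_2$ until the distance is
$3\rho_0$. Take unitary coordinates centred at $x_2$ in which the new centre is
$(3\rho_0,0)$. Over $B(\rho)$ we now have two K\"ahler forms on $V_{3\rho_0}$ with
the same areas, both standard near the boundary: the present one and
$\sigma_{3\rho_0}$. Interpolate linearly between them, and then follow the family
$(V_t,\sigma_t)$ to $t=0$. The class of the symplectic form is constant throughout.
By Moser's theorem, $(X,\omega)$ is identified with the manifold obtained from $Y$
by replacing $B(\rho)$ with its preimage in $(V_0,\sigma_0)$. The identification
preserves $T$, $E_1$ and $E_2$.

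Now let the second centre range over the exceptional curve $\pp^1\subset V$. The
group $U(2)$ acts transitively on this curve, and the stabilizer of the original
centre preserves $\sigma_0$. Transporting $\sigma_0$ by $U(2)$ thus gives K\"ahler
forms on all these blow-ups, standard outside $B(\rho)$. Gluing them to
$Y-B(\rho)$, we obtain a symplectic fibre bundle over $\pp^1$ with fibre $X$, and a
tame almost-complex structure on each fibre. The base is simply-connected, so the
structure group reduces to $G$. Each fibre contains a holomorphic sphere in the
class $C$. The bundle is therefore classified by a map $s\colon\pp^1\to\cald_G$,
and its image lies in a single $(\cald_k)_G$.

The number $\langle u_k,s\rangle$ is, up to sign, the degree of the line bundle over
$\pp^1$ with fibre $H^1(C,N_C)$, where $N_C$ is the normal bundle. This line bundle
is $U(2)$-homogeneous, so we need only its weight. The curve $C\subset V_0$ is
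covered by the charts $(b,e)$ and $(b^{-1},z_2)$, where $z_1=eb$ and $z_2=eb^2$. It
is given in them by $e=0$ and $z_2=0$. Hence $H^1(C,N_C)$ is spanned by the
\v{C}ech cocycle $b^{-1}\partial_e$. The element ${\rm diag}(t_1,t_2)$ multiplies
$b$ by $t_2/t_1$ and $e$ by $t_1^2/t_2$, so it pushes this cocycle forward to
$t_1b^{-1}\partial_e$. This is the weight of the tautological bundle, which has
degree $-1$.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:general}}
By Lemmas~\ref{l:kummer} and \ref{l:lagrangian}, it suffices to prove the statement
about $K_n(X,\omega)$ for the blow-up $X$ of an admissible $Y$. Replacing $f$ by its
inverse and shifting the indices if necessary, we may assume that $q(f)=1$ and that
$k=0$ in Proposition~\ref{p:loop}.

Let $\gamma\in\pi_1(G)$ correspond to $s$, and let $\gamma_k=f^k\gamma f^{-k}$.
Conjugation by $f$ on $G$, together with the action of $f$ on $\calj$, gives a
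self-map of $\calj_G$. By Proposition~\ref{p:pieces} it takes $(\cald_k)_G$ to
$(\cald_{k+1})_G$. So $\gamma_k$ is represented by a sphere
$s_k\colon S^2\to(\cald_k)_G$, and
\begin{equation}\label{e:dual}
\langle u_j,s_k\rangle=\begin{cases}\pm1&\text{if }j=k,\\0&\text{if }j\neq k.\end{cases}
\end{equation}
Thus the $\gamma_k$ are linearly independent in $\pi_1\ham(X,\omega)$. Since $f$ is
smoothly isotopic to the identity, they all have the same image in $\pi_1\diff(X)$.
This proves that $K_1(X,\omega)$ has infinite rank.

For the higher groups we use the disjointness of the $\cald_k$. Let $S\subset\zz$
be finite. After joining the $s_k$ to a base point, we have maps
\[
\calj_G\xleftarrow{\ \bigvee s_k\ }\bigvee_{k\in S}S^2
\xrightarrow{\ \iota\ }\bigvee_{k\in S}\pp^\infty,
\]
where $\iota$ is the inclusion, with the spheres oriented according to the signs in
\eqref{e:dual}.

\begin{lemma}\label{l:wedge}
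If $\xi\in\pi_{n+1}(\bigvee_SS^2)$, $n\geq1$, maps to zero in $\pi_{n+1}(\calj_G)$,
then $\iota_*\xi=0$.
\end{lemma}
\begin{proof}
The map $\bigvee s_k$ extends over $\bigvee_SS^2\cup_\xi e^{n+2}$, which we replace
by a homotopy equivalent finite simplicial complex $B$. The preimages
$Z_k\subset B$ of the sets $(\cald_k)_G$, $k\in S$, are closed and disjoint.
Subdivide $B$ so finely that no simplex meets two of them. Let $B_k$ be the
subcomplex of simplices that miss $Z_k$. Then $u_k$ pulls back to $H^2(B,B_k;\zz)$,
so it is represented by a map $B\to\pp^\infty$ sending $B_k$ to the base point. On
each simplex at most one of these maps differs from the base point. Together they
define a map $B\to\bigvee_S\pp^\infty$. By \eqref{e:dual} and the Hurewicz theorem,
its restriction to $\bigvee_SS^2$ is homotopic to $\iota$. Since $\xi$ is zero in
$B$, we get $\iota_*\xi=0$.
\end{proof}

The rational homotopy Lie algebra of $\Omega\bigvee_\zz S^2$ is the free graded Lie
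algebra $\mathbb L$ on generators $\xi_k$ of degree one. It maps to
$\pi_*(G)\otimes\qq$ by $\xi_k\mapsto\gamma_k$. Through $\iota$ and the Hurewicz
map, it also maps to the Pontryagin algebra
\[
R=H_*\Big(\Omega\bigvee_\zz\pp^\infty;\qq\Big)
=\qq\langle\xi_k\mid k\in\zz\rangle/(\xi_k^2\mid k\in\zz),
\]
the free product of copies of $H_*(S^1;\qq)$; see \cite{FHT}. Each element of
$\mathbb L$ involves finitely many generators. So by Lemma~\ref{l:wedge}, an
element that vanishes in $\pi_*(G)\otimes\qq$ vanishes in $R$.

Put $y_k=\xi_{2k+1}-\xi_{2k}$. The algebra $R$ has a basis of words in the $\xi_k$
in which adjacent letters differ. One such word is
\[
\xi_{2k_1+1}\,\xi_{2k_2}\,\xi_{2k_3+1}\,\xi_{2k_4}\cdots\qquad(n\text{ letters}).
\]
It occurs with coefficient $\pm1$ in $y_{k_1}\cdots y_{k_n}$, and in no other
monomial in the $y_k$. Hence the $y_k$ generate a free associative subalgebra of
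$R$, and the free graded Lie algebra on the $y_k$ embeds in $R$. It therefore
embeds in $\pi_*(G)\otimes\qq$.

The generators of its image are the loops $\gamma_{2k+1}-\gamma_{2k}$, which lie in
$K_1(X,\omega)$. By naturality of the Samelson product, the whole image lies in
$\bigoplus_nK_n(X,\omega)\otimes\qq$. A free graded Lie algebra on infinitely many
generators of degree one is infinite-dimensional in every degree $n\geq1$. Both
theorems follow. \qed

\begin{thebibliography}{99}

\bibitem{AGK} M.~Abreu, G.~Granja and N.~Kitchloo, Compatible complex structures on
symplectic rational ruled surfaces, \emph{Duke Math. J.} 148 (2009).

\bibitem{AM} M.~Abreu and D.~McDuff, Topology of symplectomorphism groups of
rational ruled surfaces, \emph{J. Amer. Math. Soc.} 13 (2000).

\bibitem{Ba} D.~Baraglia, Non-trivial smooth families of K3 surfaces,
\emph{Math. Ann.} 387 (2023).

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven, \emph{Compact
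Complex Surfaces}, second edition, Springer, 2004.

\bibitem{FHT} Y.~F\'elix, S.~Halperin and J.-C.~Thomas, \emph{Rational Homotopy
Theory}, Springer, 2001.

\bibitem{Gr} M.~Gromov, Pseudo holomorphic curves in symplectic manifolds,
\emph{Invent. Math.} 82 (1985).

\bibitem{Ke} J.~K\k{e}dra, Fundamental group of $\symp(M,\omega)$ with no circle
action, \emph{Arch. Math. (Brno)} 45 (2009).

\bibitem{Kr} P.~Kronheimer, Some non-trivial families of symplectic structures,
preprint, 1997.

\bibitem{LLW} J.~Li, T.-J.~Li and W.~Wu, Symplectic $(-2)$-spheres and the
symplectomorphism group of small rational 4-manifolds II, \emph{Trans. Amer. Math.
Soc.} 375 (2022).

\bibitem{Lin} J.~Lin, The family Seiberg--Witten invariant and nonsymplectic loops
of diffeomorphisms, preprint, 2022.

\bibitem{McD-ruled} D.~McDuff, The structure of rational and ruled symplectic
4-manifolds, \emph{J. Amer. Math. Soc.} 3 (1990).

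\bibitem{McD-blowup} D.~McDuff, The symplectomorphism group of a blow up,
\emph{Geom. Dedicata} 132 (2008).

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic Curves and Symplectic
Topology}, second edition, Amer. Math. Soc., 2012.

\bibitem{ME} J.~Mu\~noz-Ech\'aniz, Configurations of Lagrangian spheres in K3
surfaces, arXiv:2507.15039.

\bibitem{Sei} P.~Seidel, $\pi_1$ of symplectic automorphism groups and invertibles
in quantum homology rings, \emph{Geom. Funct. Anal.} 7 (1997).

\bibitem{ShS} N.~Sheridan and I.~Smith, Symplectic topology of K3 surfaces via
mirror symmetry, \emph{J. Amer. Math. Soc.} 33 (2020).

\bibitem{SS} V.~Shevchishin and G.~Smirnov, Elliptic diffeomorphisms of symplectic
4-manifolds, arXiv:1708.01518.

\bibitem{Sm-K3} G.~Smirnov, Symplectic mapping class groups of K3 surfaces and
Seiberg--Witten invariants, \emph{Geom. Funct. Anal.} 32 (2022).

\bibitem{Sm-tori} G.~Smirnov, Symplectic mapping class groups of blowups of tori,
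arXiv:2208.07916.

\bibitem{Sp} E.~Spanier, \emph{Algebraic Topology}, McGraw--Hill, 1966.

\end{thebibliography}

\end{document}
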